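\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\uH}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\sv}{\mathsf v}
\newcommand{\fsl}{\mathfrak{sl}_2}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title[Triple products in bounded intervals]{Triple products in bounded spectral
intervals and deformations of hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
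Bernstein and Reznikov conjectured a Lindel\"of bound for the triple products of Maass
forms on a closed hyperbolic surface. We prove an averaged form of their conjecture, with an
asymptotic formula, on spectral intervals of any fixed length. It holds for almost every
surface satisfying a local geometric condition, and so for a Weil--Petersson random surface
of large genus with probability tending to one. On these surfaces the exponent $5/3$ of
Bernstein and Reznikov, and the Weyl exponent $4/3$, are replaced by $1$. The cancellation
comes from deforming the surface.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Maass forms}
Let $Y=\G\backslash\uH$ be a closed oriented hyperbolic surface, and let $dv$ be its area
measure scaled to have mass one. Choose an orthonormal basis $\{\phi_i\}$ of $L^2(Y,dv)$
consisting of real Laplace eigenfunctions, or Maass forms. All but finitely many eigenvalues
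have the form $\frac14+t_i^2$ with $t_i>0$, and we omit the others from sums over $i$.
Weyl's law holds on intervals of any fixed length $L>0$ (see \cite{Be}):
\begin{equation}\label{weyl}
\#\{i:\ T\le t_i\le T+L\}\sim\frac{\operatorname{area}(Y)}{2\pi}\,LT,\qquad T\to\infty .
\end{equation}

\subsection{Triple products}
Fix two nonconstant real Maass forms $\phi,\phi'$ of norm one, with eigenvalues
$\frac{1-\tau^2}4$ and $\frac{1-\tau'^2}4$, where $\tau,\tau'\in i\R_{\ge0}\cup(-1,0)$. Put
\[
c_i=\int_Y\phi\phi'\phi_i\,dv,\qquad d_i=t_i^2e^{\pi t_i}c_i^2 .
\]
Selberg \cite{Se} asked for the size of such coefficients. Their exponential decay was
established by Good \cite{Go} and Sarnak \cite{Sa}. Bernstein and Reznikov \cite{BR1} proved
that $\sum_{t_i\le T}d_i\ll T^2$ and conjectured that
\begin{equation}\label{conj}
d_i\ll t_i^{\eps}\quad\text{for every }\eps>0 .
\end{equation}
For Hecke eigenforms, Watson's formula \cite{Wa} identifies $d_i$, up to a factor
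$t_i^{o(1)}$, with the central value of a triple $L$-function of conductor about $t_i^8$.
In that case \eqref{conj} is the Lindel\"of hypothesis.

In \cite{BR2}, which is our starting point, Bernstein and Reznikov showed that the sum of the
$d_i$ over an interval of length about $T^{1/3}$ around $T$ is $O(T^{5/3})$. The expected
bound for such an interval is the Weyl bound $O(T^{4/3+\eps})$. For the modular group it was
proved by Suvitie \cite{Suv} when the fixed forms are holomorphic, and by Blomer, Jana and
Nelson \cite{BJN} in general. Adve, Bonifacio, Kravchuk, Maz\'a\v c, Pal, Radcliffe and
Rogelberg \cite{ABK} proved it for holomorphic forms on any cocompact lattice.

The exponent $4/3$ is a barrier for these methods. They transform a sum over an interval of
length $L$ into a main term of size $LT$ and a dual spectral sum. Estimated by absolute
values, the dual sum has size $T^{3/2}L^{-1/2}$ even if \eqref{conj} is assumed. This exceeds
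the main term as soon as $L<T^{1/3}$.

\subsection{Results}\label{results}
We show that on typical surfaces the length $T^{1/3}$ can be replaced by any positive
constant. Call $Y$ \emph{$R$-sparse} if every closed ball of radius $R$ in $\uH$ contains at
most $R^3$ points of any $\G$-orbit. This is an open condition on $Y$, and it holds when the
injectivity radius exceeds $R$. The words ``almost every'' refer to the Lebesgue measure
class on the moduli space of a fixed genus. Put
\[
C(\phi,\phi')=\frac8\pi\,\cos\frac{\pi\tau}2\,\cos\frac{\pi\tau'}2\,
\bigl(1+\langle\phi,\phi'\rangle^2\bigr)>0 .
\]

\begin{thm}
There are absolute constants $R_0,C_0$ such that, for every integer $R\ge R_0$, almost every
$R$-sparse surface $Y$ has the following properties for some $\delta=\delta(Y)>0$. Let
$\phi,\phi'$ be any Maass forms on $Y$ as above, and let $h$ be any function whose Fourier
transform lies in $C_c^\infty(\R)$. Then
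\begin{equation}\label{main}
\sum_i d_i\,h(t_i-T)=C(\phi,\phi')\,T\int_\R h(t)\,dt+O(T^{1-\delta}).
\end{equation}
In particular, for every fixed $L>0$,
\begin{equation}\label{sharp}
\sum_{T\le t_i\le T+L}d_i\sim C(\phi,\phi')\,LT,
\qquad\text{and hence}\qquad d_i=o(t_i).
\end{equation}
If the Fourier transform of $h$ vanishes near $0$, then the sum in \eqref{main} is
$O(T^{1/2+\eps_R})$, where $\eps_R=C_0(\log R)/R$.
\end{thm}

The implied constants depend on $Y,R,\phi,\phi'$ and $h$. By \eqref{weyl}, formula
\eqref{sharp} says that the mean of the $d_i$ over $[T,T+L]$ has a limit which does not
depend on $L$. The last assertion is nearly square-root cancellation in a sum of about $T$
terms.

\begin{cor}
The Weil--Petersson probability that a surface of genus $\mathsf g$ satisfies \eqref{main}
and \eqref{sharp} for all $\phi,\phi',h,L$ tends to $1$ as $\mathsf g\to\infty$.
\end{cor}

\subsubsection*{Remarks}
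1. We do not prove \eqref{conj}. Nor does the proof exhibit a specific surface to which the
theorem applies. Arithmetic surfaces form a null set, so nothing follows for $L$-functions.
For them, the analogue of \eqref{sharp} would lower the exponent of the conductor from $1/6$
to $1/8$.

2. The surface is fixed while $T\to\infty$, and the statements hold for all large $T$. This
differs from the usual regime for random surfaces, where the eigenvalue stays bounded and the
genus grows (see, e.g., \cite{KT}). For the hyperbolic circle problem on a fixed surface,
nearly optimal bounds at almost every centre are given in \cite{CD} and \cite{Vo}.

3. The comparison of the diagonal Hermitian form with model forms is due to Bernstein and
Reznikov. Test vectors which are not pure tensors were suggested in \cite{BJN} and used in
\cite{ABK}. Our induction on scales is patterned on decoupling arguments such as \cite{BD},
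though it uses no decoupling theorem. The infinitesimal deformations are built by the
classical device of Poincar\'e series.

\medskip
Section \ref{outline} deduces the results from a spectral estimate and a geometric estimate.
The first is proved in Section \ref{model} and the second in Sections
\ref{diagonal}--\ref{proofmain}. Statements are referred to by the number of their
subsection. We write $\hat v(\xi)=\int v(x)e^{ix\xi}dx$, and call a quantity
\emph{negligible} if it is $O(T^{-A})$ for every $A$.

\section{Outline of the proof}\label{outline}

\subsection{Automorphic representations}\label{reps}
Let $G=PGL_2(\R)$, $K=PO(2)$ and $X=\G\backslash G$, with its invariant probability measure.
Then $Y=X/K$. The space $X$ has two components, distinguished by $\sgn=\sgn\det$. We write
$n(x)$ and $a(y)$ for the maps $z\mapsto z+x$ and $z\mapsto yz$.

The smooth class one representation $(\pi_\tau,V_\tau)$ is realized on functions on the line
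by
\[
\pi_\tau(g)v(x)=|(g^{-1})'(x)|^{\frac{1-\tau}2}\,v(g^{-1}x).
\]
It contains all Schwartz functions and the $K$-fixed vector
$e_\tau=(1+x^2)^{(\tau-1)/2}$. We normalize its invariant Hermitian form $P$ by
$P(e_\tau)=1$. For imaginary $\tau$ this gives $P(v)=\pi^{-1}\int|v|^2$. There are isometric
$G$-maps $\nu:V_\tau\to C^\infty(X)$ and $\nu':V_{\tau'}\to C^\infty(X)$ which send the
$K$-fixed vectors to $\phi$ and $\phi'$. In the same way $\phi_i$ gives a map $\nu_i$ on
$V_{\lambda_i}$, where $\lambda_i=2it_i$.

The space $L^2(X)$ is the orthogonal sum of the representations generated by the functions
$\phi_i$, those generated by the functions $\sgn\cdot\phi_i$, and discrete series. The
Casimir operator acts on the first two kinds by the eigenvalue of $\phi_i$, and on the
discrete series by nonpositive scalars.

\subsection{Hermitian forms and test vectors}
Let $E$ be the smooth completion of $V_\tau\otimes V_{\tau'}$, with its unitary form $P_E$.
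For $w\in E$ let $\Delta w\in C^\infty(X)$ be the restriction of $(\nu\otimes\nu')w$ to the
diagonal of $X\times X$. The diagonal form of \cite{BR1} is
\[
H_\Delta(w,\tilde w)=\langle\Delta w,\Delta\tilde w\rangle_{L^2(X)} .
\]
Fix $\chi_1\in C_c^\infty(\R)$ with $\|\chi_1\|_2=1$. For $\chi\in C_c^\infty(\R)$ and large
$T$ define
\begin{equation}\label{test}
w(x,y)=\chi_1(x+y)\,\chi(\log(x-y))\,(x-y)^{\frac{\tau+\tau'-1}2-iT}\qquad(x>y),
\end{equation}
and $w(x,y)=0$ for $x\le y$. Let $\tilde w$ be the vector defined in the same way by a second
function $\tilde\chi$. Put
\[
w^\flat(x,y)=w(y,x),\qquad \sigma=\re(\tau+\tau').
\]

\subsection{The spectral estimate}\label{spec}
The following holds on every surface.

\begin{prop}
There is a constant $p_0=p_0(\tau,\tau')>0$ with the following properties.
\begin{enumerate}
\item[(a)] $P_E(w,\tilde w)=p_0T^\sigma\bigl(\langle\chi,\tilde\chi\rangle+O(T^{-1})\bigr)$.
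\item[(b)] Suppose that $H_\Delta(w,w)\ll T^\sigma$ for every $\chi$. Then, for
$h=\hat\chi\,\overline{\hat{\tilde\chi}}$ and every $\eps>0$,
\[
H_\Delta(w,\tilde w+\tilde w^\flat)=
\frac{p_0T^{\sigma-1}}{16\cos\frac{\pi\tau}2\cos\frac{\pi\tau'}2}
\Bigl(\sum_id_i\,h(t_i-T)+O(T^\eps)\Bigr).
\]
\end{enumerate}
\end{prop}

\subsection{The geometric estimate}\label{geom}

\begin{prop}
Let $R\ge R_0$. For almost every $R$-sparse $Y$ there is $\delta>0$ such that, for all
$\phi,\phi',\chi,\tilde\chi$,
\begin{align*}
H_\Delta(w,\tilde w)&=P_E(w,\tilde w)+O(T^{\sigma-\delta}),\\
H_\Delta(w,\tilde w^\flat)&=\langle\phi,\phi'\rangle^2P_E(w,\tilde w)+O(T^{\sigma-\delta}).
\end{align*}
If $\chi$ and $\tilde\chi$ have disjoint supports, then both left sides are
$O(T^{\sigma-1/2+\eps_R})$.
\end{prop}

Here is the idea. The form $H_\Delta(w,\tilde w)$ is an oscillatory integral over quadruples
of points of $\partial\uH$. Its amplitude is bounded and varies at scale $1/T$. The
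quadruples which consist of two very close pairs give the main term. For the others we need
nearly square-root cancellation.

When $\G$ is deformed, the boundary points move. In coordinates which follow this motion the
amplitude depends slowly on the deformation, while the phase depends on it rapidly. A sparse
surface has many deformations. After any magnification of the boundary, there is one which
looks like a prescribed bump, up to a few copies of that bump, a M\"obius field and a small
error. So, in a high moment over moduli space, a collection of quadruples can contribute only
if each of its points is matched with another one. This gives square-root cancellation, with
a small loss, each time the scale is divided by a large constant.

\subsection{Proof of Theorem \ref{results}}
First let $h=\hat\chi\,\overline{\hat{\tilde\chi}}$, so that
$\int h=2\pi\langle\chi,\tilde\chi\rangle$. Propositions \ref{geom} and \ref{spec}(a) verify
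the hypothesis of Proposition \ref{spec}(b). Comparing the two formulas for
$H_\Delta(w,\tilde w+\tilde w^\flat)$ gives \eqref{main}. It also gives the bound
$O(T^{1/2+\eps_R})$ when the supports are disjoint.

By the theorem of Dixmier and Malliavin \cite{DM}, every $u\in C_c^\infty(\R)$ is a finite
sum of convolutions $u_1*u_2$ of functions in $C_c^\infty(\R)$, where
$\operatorname{supp}u_1\subset\operatorname{supp}u$ and $u_2$ is supported in a prescribed
neighbourhood of $0$. This proves both assertions for general $h$.

The indicator function of $[0,L]$ has majorants and minorants $h$ of this kind with $\int h$
arbitrarily close to $L$. Since $d_i\ge0$, the asymptotic formula \eqref{sharp} follows. It
gives $\limsup d_i/t_i\le C(\phi,\phi')L$ for every $L>0$. \qed

\subsection{Proof of Corollary \ref{results}}
Fix a large $R\ge R_0$. Monk and Thomas \cite{MT} show that, with probability tending to $1$,
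the following holds at every point of $Y$: each geodesic loop of length less than
$\frac14\log\mathsf g$ is homotopic to a power of the shortest loop. For large $\mathsf g$, a
ball of radius $R$ then contains at most $1+4R/\operatorname{sys}(Y)$ points of an orbit. By
Mirzakhani \cite[Theorem 4.2]{Mi}, the upper limit of the probability that
$\operatorname{sys}(Y)<\eps$ is $O(\eps^2)$. Take $\eps=5R^{-2}$. We find that $Y$ is
$R$-sparse with probability $1-O(R^{-4})-o(1)$. Now apply the theorem and let $R\to\infty$.
\qed

\section{Model trilinear functionals}\label{model}
In this section we prove Proposition \ref{spec}.

\subsection{The unitary form}
The invariant form on $V_\tau$ is
\[
P(v)=\frac{p_\tau}{2\pi^2}\int|\hat v(\xi)|^2|\xi|^{\re\tau}d\xi,\qquad
p_\tau=\frac{2^{-\re\tau}}\pi\,\Bigl|\G\Bigl(\frac{1-\tau}2\Bigr)\Bigr|^2\cos\frac{\pi\tau}2 .
\]
For imaginary $\tau$ we have $p_\tau=1$. For real $\tau$ the constant follows from
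\[
\hat e_\tau(\xi)=\frac{2\sqrt\pi\,|\xi/2|^{-\tau/2}}{\G(\frac{1-\tau}2)}K_{\tau/2}(|\xi|),
\qquad \int_0^\infty K_{\tau/2}(\xi)^2d\xi=\frac{\pi^2}{4\cos(\pi\tau/2)} .
\]
The vector \eqref{test} has frequency $\pm T/(x-y)$ in each variable. So the Fourier
multiplier $|\xi|^{\re\tau}|\xi'|^{\re\tau'}$ sends it to
$(T/(x-y))^\sigma w+O(T^{\sigma-1})$. This proves part (a), with
$p_0=p_\tau p_{\tau'}/(2\pi^2)$.

\subsection{Model and automorphic functionals}
For $\lambda=2it$ put $\alpha=\frac{\tau'-\tau-1}2$ and $\alpha'=\frac{\tau-\tau'-1}2$. Both
have real part greater than $-1$. For $u\in E$ define
\[
T_\lambda^+u(z)=\pi^{-2}\iint u(x,y)\,|x-y|^{it-\frac{\tau+\tau'+1}2}\,
|x-z|^{\alpha-it}\,|y-z|^{\alpha'-it}\,dx\,dy .
\]
Define $T^-_\lambda$ by inserting the factor $\sgn((x-y)(z-x)(z-y))$. The functionals
$l_\lambda^\pm(u\otimes v)=\pi^{-1}\int T^\pm_\lambda u\cdot v$ on $E\otimes V_\lambda$ are
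nonzero. The first is $G$-invariant and the second transforms by $\sgn$.

An invariant trilinear functional on three irreducible admissible representations of $G$ is
unique up to a scalar (see \cite{Lo} and \cite[\S4.2]{BR2}). Hence there are constants
$a_i^\pm$ such that
\[
\int_X\Delta u\cdot\nu_i(v)=a_i^+\,l^+_{\lambda_i}(u\otimes v),\qquad
\int_X\Delta u\cdot\nu_i(v)\sgn=a_i^-\,l^-_{\lambda_i}(u\otimes v).
\]
The two representations attached to $\phi_i$ therefore contribute
\begin{equation}\label{contrib}
\sum_\pm|a_i^\pm|^2\,\frac1\pi\int T^\pm_{\lambda_i}u\cdot\overline{T^\pm_{\lambda_i}\tilde u}\,dz
\end{equation}
to $H_\Delta(u,\tilde u)$. By \cite[Appendix A]{BR1},
\[
l^+_\lambda(e_\tau\otimes e_{\tau'}\otimes e_\lambda)=
\frac{\G(\frac{1+\tau-\tau'-\lambda}4)\G(\frac{1-\tau+\tau'-\lambda}4)
\G(\frac{1-\tau-\tau'+\lambda}4)\G(\frac{1-\tau-\tau'-\lambda}4)}
{\pi^{3/2}\,\G(\frac{1-\tau}2)\G(\frac{1-\tau'}2)\G(\frac{1-\lambda}2)} .
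\]
Multiplying this by $a_i^+$, at $\lambda=\lambda_i$, gives $c_i$. Stirling's formula then
yields
\begin{equation}\label{a-d}
|a_i^+|^2=\frac{\pi^4p_0\,t_i^\sigma}{16\cos\frac{\pi\tau}2\cos\frac{\pi\tau'}2}\;d_i\,
\bigl(1+O(t_i^{-1})\bigr).
\end{equation}

\subsection{The model functionals on test vectors}\label{Z}
Put $Z^\pm_u(\zeta)=|z|^{1+\lambda}T_\lambda^\pm u(z)$, where $z=1/\zeta$. This substitution
is an isometry from $L^2(dz)$ to $L^2(d\zeta)$.

\begin{lem}
Let $\eps>0$ be small and $|t-T|\le T^\eps$. Then each of the functions $Z^+_w$,
$Z^+_{w^\flat}$, $Z^-_w$ and $-Z^-_{w^\flat}$ differs from
$(2\pi^2)^{-1}\hat\chi(t-T)\hat\chi_1(T\zeta)$ by $O(T^{-3/2+5\eps})$ in $L^2(d\zeta)$.
\end{lem}

\begin{proof}
Apart from the factors involving $z$, the integrand is
\[
\chi_1(x+y)\,\chi(\log|x-y|)\,|x-y|^{-1+i(t-T)} .
\]
Its derivatives of order $j$ are $O(T^{j\eps})$. Integrate by parts in $x$, using the exact
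antiderivatives of $|x-z|^{\alpha-it}$ and $\sgn(x-z)|x-z|^{\alpha-it}$. Each step gains a
factor $O(T^{\eps-1}(1+|z|))$. So the range $|z|\le T^{1-2\eps}$ is negligible, and so is the
claimed main term in that range.

In the remaining range $|\zeta|<T^{2\eps-1}$, the sign in $T_\lambda^-$ equals $\sgn(x-y)$,
and
\[
|1-\zeta x|^{\alpha-it}|1-\zeta y|^{\alpha'-it}=e^{iT\zeta(x+y)}+O(T^{4\eps-1}).
\]
It remains to integrate in the variables $x+y$ and $\log|x-y|$.
\end{proof}

\subsection{Proof of Proposition \ref{spec}(b)}
The Casimir operator $\mathcal C$ of the diagonal action is a second order differential
operator in $(x,y)$. The function $(x-y)^{-iT}$ is translation invariant and homogeneous, so
it is an eigenfunction of $\mathcal C$, with eigenvalue $T^2+O(T)$. Therefore
\[
(\mathcal C-T^2)^jw=T^j\,b_j\,(x-y)^{-iT},
\]
where $b_j$ stays in a bounded subset of $C_c^\infty(\{x>y\})$. The map $\Delta$ is
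continuous and commutes with $\mathcal C$. Hence $\|(\mathcal C-T^2)^j\Delta w\|\ll T^{j+C}$
with $C$ independent of $j$. It follows that the projection of $\Delta w$ away from the
representations with $|t_i-T|\le T^\eps$ is negligible.

Choose for a moment $\chi$ with $\hat\chi\ne0$ on $[-1,1]$. The hypothesis, \eqref{contrib}
and Lemma \ref{Z} give
\begin{equation}\label{unit}
\sum_{|t_i-T|\le1}\bigl(|a_i^+|^2+|a_i^-|^2\bigr)\ll T^{1+\sigma}
\end{equation}
for all large $T$. For general $\chi,\tilde\chi$ and $|t_i-T|\le T^\eps$, the same lemma
shows that $\phi_i$ contributes
\[
\frac{|a_i^+|^2h(t_i-T)}{\pi^4T}+O\bigl(T^{-2+5\eps}(|a_i^+|^2+|a_i^-|^2)\bigr)
\]
to $H_\Delta(w,\tilde w+\tilde w^\flat)$. Sum over $i$, use \eqref{a-d} and \eqref{unit}, and
rename $\eps$. \qed

\section{The diagonal form}\label{diagonal}
In this section we reduce Proposition \ref{geom} to an estimate on average over moduli.
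Choose a power $T_0$ of $2$ with $T_0\le T\le2T_0$. For a function $f$ on $X$ write
\[
f(g;x)=f(g\,n(x)\,a(1/T_0)).
\]

\subsection{Reduction to integrals along horocycles}
Let $w_\zeta$ be the translate of $w$ by the inverse of the map $x\mapsto x/(1-\zeta x)$. For
small $\zeta$,
\[
w_\zeta(x,y)=b(x,y,\zeta)\,e^{iT\Psi(x,y,\zeta)},\qquad
\Psi=\log\frac{(1-\zeta x)(1-\zeta y)}{x-y},
\]
where $b$ is smooth and independent of $T$. Take a compact convex set $D\subset\{x>y\}$, from
a fixed countable exhaustion, whose interior contains the supports of $w$ and $\tilde w$. At
$\zeta=0$ we have
\[
(\partial_\zeta\Psi,\partial_\zeta^2\Psi)=-(x+y,\;x^2+y^2),
\]
and this map is bi-Lipschitz on compact subsets of $\{x>y\}$. So there is $\zeta_D>0$ such
that, for $|\zeta|\le2\zeta_D$ and uniformly on a neighbourhood of $D$,
\begin{equation}\label{Psi}
|\partial_x\Psi|\asymp|\partial_y\Psi|\asymp1,\qquad
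(x,y)\mapsto(\partial_\zeta\Psi,\partial^2_\zeta\Psi)\ \text{ is bi-Lipschitz}.
\end{equation}

Choose a Schwartz function $\eta$ with $\hat\eta\in C_c^\infty(\R\setminus0)$ and
$\hat\eta(\xi)=1$ for $C^{-1}\le|\xi|\le C$, where $C$ is large in terms of $D$. Put
$f=\nu(\eta)$ and $f'=\nu'(\eta)$. By \eqref{Psi} and non-stationary phase, convolution with
$T_0\eta(T_0\,\cdot)$ in both variables changes $w_\zeta$ negligibly in every Schwartz
seminorm. Since $\pi_\tau(n(x)a(1/T_0))\eta=T_0^{(1-\tau)/2}\eta(T_0(\,\cdot-x))$, we obtain
\begin{equation}\label{repro}
(\nu\otimes\nu')w_\zeta\,(g,g')=T_0^{1+\frac{\tau+\tau'}2}
\iint w_\zeta(x,y)f(g;x)f'(g';y)\,dx\,dy
\end{equation}
up to a negligible error.

The form $H_\Delta$ is $G$-invariant, so we may average it over $\zeta$ against a bump
function of integral one and small support. Thus, up to negligible errors, both
$T_0^{-\sigma}H_\Delta(w,\tilde w)$ and $T_0^{-\sigma}H_\Delta(w,\tilde w^\flat)$ have the
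form
\begin{equation}\label{I}
I_T=T_0^2\int_X\iint B(\bx,\zeta)\,e^{iT(\Psi(x_1,x_2,\zeta)-\Psi(x_3,x_4,\zeta))}
\prod_{i=1}^4f_i(g;x_i)\,d\bx\,d\zeta\,dg .
\end{equation}
Here $B$ is smooth, independent of $T$, and supported in
$D\times D\times[-\zeta_D,\zeta_D]$. In the first case
$(f_1,\dots,f_4)=(f,f',\bar f,\bar f')$. In the second case it is $(f,f',\bar f',\bar f)$,
because $\Delta\tilde w^\flat$ is the restriction of $(\nu'\otimes\nu)\tilde w$ to the
diagonal.

Let $\vartheta_0\in C_c^\infty(\R^2)$ equal $1$ for $|z|\le1$ and vanish for $|z|\ge2$. Put
$\vartheta(z)=\vartheta_0(z)-\vartheta_0(2z)$ and $z=(x_3-x_1,x_4-x_2)$. Denote by
$I_T^{\rho_0}$ and $I_{T,\rho}$ the integral \eqref{I} with the extra factor
$\vartheta_0(z/\rho_0)$ and $\vartheta(z/\rho)$ respectively. With $\rho_0$ and $\rho$ powers
of $2$,
\begin{equation}\label{split}
I_T=I_T^{\rho_0}+\sum_{\rho_0<\rho\ll1}I_{T,\rho}.
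\end{equation}

\subsection{The main term}\label{near}

\begin{lem}
Let $\kappa>0$ be small enough in terms of $Y$, and let
$T_0^\kappa\le T_0\rho_0\le2T_0^\kappa$. Up to $O(T^{\sigma-\kappa})$, the quantity
$T_0^\sigma I_T^{\rho_0}$ equals $P_E(w,\tilde w)$ in the first case and
$\langle\phi,\phi'\rangle^2P_E(w,\tilde w)$ in the second.
\end{lem}

\begin{proof}
The integral over $X$ in \eqref{I} equals $\int_XF_1(g)F_2(g\,n(T_0(x_2-x_1)))\,dg$, where
\[
F_i(g)=f_i(g)\,f_{i+2}(g\,n(T_0(x_{i+2}-x_i))),\qquad i=1,2 .
\]
On the support of the cutoff, $\|F_i\|_{C^j}\ll T^{2j\kappa}$.

On each component of $X$ the horocycle flow mixes polynomially \cite{Ra}. That is, the
correlation of $F_1$ and $F_2$ at time $t$ differs from the product of their means by
$O(|t|^{-c}\|F_1\|_{C^j}\|F_2\|_{C^j})$, for some $c=c(Y)>0$ and some $j$. Each $F_i$ has the
same mean on both components. Indeed, the twists of $V_\tau$ and $V_{\tau'}$ by $\sgn$ have
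no $K$-fixed vector, so they are orthogonal in $L^2(X)$ to the images of $\nu$ and $\nu'$.

Now $|x_1-x_2|\gg1$, and the region of integration has measure $O(\rho_0^2)$. So we may
replace the integral over $X$ by $\int F_1\cdot\int F_2$, at a total cost
$O(T^{(4j+2)\kappa-c})$. This is $O(T^{-\kappa})$ for small $\kappa$.

The mean $\int F_i$ is a Schwartz function of $T_0(x_{i+2}-x_i)$, because
$\hat\eta\in C_c^\infty(\R\setminus0)$. Hence the cutoff $\vartheta_0$ can be removed with a
negligible error. By \eqref{repro}, what remains is $T_0^{-\sigma}$ times the inner product
in $L^2(X\times X)$ of $(\nu\otimes\nu')w$ with $(\nu\otimes\nu')\tilde w$ or with
$(\nu'\otimes\nu)\tilde w$. Finally,
$\langle\nu v,\nu'v'\rangle=\langle\phi,\phi'\rangle P(v,v')$ if $\tau=\tau'$. If
$\tau\ne\tau'$, then both $\langle\nu v,\nu'v'\rangle$ and $\langle\phi,\phi'\rangle$ vanish.
\end{proof}

\subsection{Main Proposition}\label{mainprop}
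Now let the surface vary. Let $\cU\subset\R^d$ be a small closed ball in a real-analytic
chart of Teichm\"uller space. Near $\cU$ choose Fuchsian representations
$\gamma\mapsto\gamma_s$ of the surface group which depend analytically on $s$. Denote their
images by $\G_s$. Let $\cU_R$ be the set of $s\in\cU$ for which $\G_s\backslash\uH$ is
$R$-sparse.

Fix a compact set $\Omega\subset G$ whose interior meets every $\G_s$-orbit for all
$s\in\cU$, and a compact neighbourhood $\Omega'$ of $\Omega$. A smooth function $\psi$
supported in $\Omega'$ defines the family of automorphic functions
\begin{equation}\label{family}
f_s(g)=\sum_\gamma\psi(\gamma_sg).
\end{equation}
Let $I_{T,\rho}(s)$ be the integral $I_{T,\rho}$ on $\G_s\backslash G$, formed from four such
families, given by $\psi_1,\dots,\psi_4$, and from an arbitrary smooth amplitude $B$. We allow
$B$ to be supported in a fixed small neighbourhood of $D\times D\times[-\zeta_D,\zeta_D]$.

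\begin{prop}
There are absolute constants $R_0,C_1$ with the following property. Fix $R\ge R_0$, $\cU$,
$D$ and $\kappa>0$. Then there is $J$ such that, whenever $N=T_0\rho\ge T_0^\kappa$,
\[
\int_{\cU_R}\ \sup_{T_0\le T\le2T_0}|I_{T,\rho}(s)|\,ds\ll
N^{-\frac12+C_1\frac{\log R}R}\,\|B\|_{C^J}\prod_{i=1}^4\|\psi_i\|_{C^J}.
\]
\end{prop}

The proof is given in Section \ref{proofmain}.

\subsection{Proof of Proposition \ref{geom}}
Put $C_0=C_1+1$ and increase $R_0$ so that $\eps_R\le\frac14$. Fix $\cU,D$ and $\kappa$.

Fourier series in finitely many charts provide a fixed sequence $\psi^{(k)}$, supported in
$\Omega'$ and with $\|\psi^{(k)}\|_{C^J}\ll k^J$, such that every smooth $\psi$ supported in
$\Omega$ is a combination of the $\psi^{(k)}$ with rapidly decreasing coefficients. There is
a similar sequence $B^{(k)}$ for the amplitudes. For $\mathbf k=(k_0,\dots,k_4)$ let
$I^{\mathbf k}_{T,\rho}$ be the integral formed from
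$B^{(k_0)},\psi^{(k_1)},\dots,\psi^{(k_4)}$. Consider
\[
\sum_{\mathbf k}(k_0\cdots k_4)^{-J-2}\sum_{T_0}\ \sum_{\rho:\,T_0\rho\ge T_0^\kappa}
(T_0\rho)^{\frac12-\eps_R}\sup_{T_0\le T\le2T_0}|I^{\mathbf k}_{T,\rho}(s)|,
\]
where $T_0$ and $\rho$ run over powers of $2$. By Proposition \ref{mainprop} this function of
$s$ is integrable on $\cU_R$. So it is finite almost everywhere.

Every smooth function on $\G_s\backslash G$ has the form \eqref{family} with $\psi$ supported
in $\Omega$. By multilinearity, for almost every $s\in\cU_R$ and for \emph{all} smooth
$B,f_1,\dots,f_4$ we therefore have
\begin{equation}\label{far}
I_{T,\rho}\ll(T_0\rho)^{-\frac12+\eps_R}\qquad(T_0\rho\ge T_0^\kappa).
\end{equation}
Discard the null sets which arise from countably many $\cU$, all $D$ and all rational
$\kappa$. On a remaining surface, \eqref{split}, \eqref{far} and Lemma \ref{near} prove the
two asymptotic formulas with $\delta=\kappa/4$.

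If $\chi$ and $\tilde\chi$ have disjoint supports, then so do $w_\zeta$ and $\tilde w_\zeta$.
Hence $B$ vanishes near the set $(x_1,x_2)=(x_3,x_4)$. Only terms with $\rho\asymp1$ then
occur in \eqref{split}, and \eqref{far} gives the last assertion. \qed

\section{Deformations}\label{deform}
Fix $s_0\in\cU$ and put $\G=\G_{s_0}$ and $\Lambda=\log T_0$. We write vector fields on the
boundary as functions of $x\in\R$, so that the pull-back is $(g^*V)(x)=V(gx)/g'(x)$. The Lie
algebra $\fsl$ is then the space of polynomials of degree at most two.

\subsection{The motion of the boundary}\label{motion}
The representations $\gamma\mapsto\gamma_s$ extend holomorphically to complex $s$ near $\cU$,
where they remain quasi-Fuchsian \cite{Sul}. By the $\lambda$-lemma \cite{MSS}, the motion of
the attracting fixed points extends to maps $m_s:\mathbb P^1(\R)\to\mathbb P^1(\C)$ with
\[
m_{s_0}=\mathrm{id},\qquad m_s\circ\gamma_{s_0}=\gamma_s\circ m_s .
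\]
These maps are injective, holomorphic in $s$, and jointly continuous in $s_0$, $s$ and the
boundary point. For $\sv\in\R^d$ let $V_\sv$ be the derivative of $m_s$ at $s_0$ in the
direction $\sv$. It is a continuous vector field.

For $g\in\Omega$ put $m(s,x)=g^{-1}m_s(gx)$. Let $M(s,\cdot)$ be the piecewise linear
function which agrees with $m(s,\cdot)$ at the points of $T_0^{-1}\Z$. Note that
$M(s_0,x)=x$.

\begin{lem}
Let $T_0$ be large, let $x,x'$ lie in a fixed bounded interval, and let $s$ be real with
$|s-s_0|\le\Lambda^{-2}$. The following bounds hold for every multi-index $j$, uniformly in
$s_0\in\cU$ and $g\in\Omega$.
\begin{enumerate}
\item[(i)] $\partial_xM=1+O(\Lambda^{-1})$, \ $\partial_s^jM\ll1$, \ and \
$\partial_s^j\bigl(M(s,x)-M(s,x')\bigr)\ll\Lambda^{|j|}|x-x'|$.
\item[(ii)] $\partial_\sv M(s_0,x)=(g^*V_\sv)(x)+O(|\sv|\Lambda/T_0)$.
\item[(iii)] $\partial_s^j\bigl[f_s(g;M(s,x))\bigr]\ll\Lambda^{|j|}\|\psi\|_{C^{|j|}}$ for
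the family \eqref{family}.
\end{enumerate}
\end{lem}

\begin{proof}
The function $m(s,x)$ is bounded on a complex ball of fixed radius around $s_0$. This bounds
$\partial_s^jM$. For $x\ne x'$, the logarithm of $(m(s,x)-m(s,x'))/(x-x')$ is holomorphic on
that ball and vanishes at $s_0$. Its real part is at most $\log(C/|x-x'|)$. By the
Borel--Carath\'eodory inequality, on a smaller ball
\begin{equation}\label{BC}
\log\frac{m(s,x)-m(s,x')}{x-x'}\ll|s-s_0|\log\frac C{|x-x'|}.
\end{equation}
Put $x_l=l/T_0$ and $y_l(s)=m(s,x_{l+1})-m(s,x_l)$. Then $T_0y_l(s)=1+O(\Lambda|s-s_0|)$ on
the complex ball of radius $1/\Lambda$. The numbers $T_0y_l$ are the slopes of $M$, so
Cauchy's estimates give (i). Differentiating \eqref{BC} at $s_0$ shows that $g^*V_\sv$ varies
by $O(|\sv|\Lambda/T_0)$ on $[x_l,x_{l+1}]$. This gives (ii).

For (iii) let $x=x_l+u/T_0$ with $0\le u\le1$. Write $g\,n(x_l)a(1/T_0)=\gamma_{s_0}k$ with
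$k\in\Omega$, and put
\[
k_s=\gamma_s^{-1}\,g\,n(m(s,x_l))\,a(y_l(s))\in PGL_2(\C).
\]
By equivariance, $k_s$ maps the points $0$, $1$ and $1+y_{l+1}/y_l$ to $m_s(k0)$, $m_s(k1)$
and $m_s(k2)$. If $|s-s_0|\le c/\Lambda$ with $c$ small, both triples are uniformly separated
on the sphere. So the holomorphic family $k_s$ stays in a fixed compact set, and
$\partial_s^jk_s\ll\Lambda^{|j|}$ on half of that ball. For real $s$, automorphy gives
\[
f_s(g;M(s,x))=f_s\bigl(k_s\,n(u)\,a(1/(T_0y_l(s)))\bigr).
\]
Now (iii) follows from the chain rule.
\end{proof}

\subsection{Localized deformations}\label{bump}
From now on $s_0\in\cU_R$. Let $o\in\uH$ be the point fixed by $K$. Given
$g_1,\dots,g_4\in G$, put
\[
\cB_{ik}=\{\beta\in g_i^{-1}\G g_k:\ \operatorname{dist}(o,\beta o)\le R\}.
\]
Each of these sets has at most $R^3$ elements. Norms of vector fields refer to the
$K$-invariant metric on the circle.

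\begin{lem}
Let $W$ be a real smooth vector field on the circle, and fix $i$. There is $\sv\in\R^d$ with
$|\sv|\ll_{\cU}R^3\|W\|_{C^3}$ such that, for $k=1,\dots,4$,
\[
g_k^*V_\sv=\sum_{\beta\in\cB_{ik}}\beta^*W+P_k+O\bigl(R^4e^{-R}\|W\|_{C^3}\bigr),
\qquad P_k\in\fsl .
\]
The last implied constant is absolute.
\end{lem}

\begin{proof}
We may assume that $\|W\|_{C^3}=1$. Let $\beta\in G$ and
$r=\operatorname{dist}(o,\beta o)$. Let $\xi_\beta$ be the endpoint of a ray from $o$ through
$\beta^{-1}o$. We claim that, for some $P_\beta\in\fsl$,
\begin{equation}\label{tail}
|\beta^*W-P_\beta|(\xi)\ll\frac{e^{-2r}}{e^{-r}+\operatorname{dist}(\xi,\xi_\beta)} .
\end{equation}
By the Cartan decomposition we may take $\beta=a(e^r)$. Subtract from $W$ the element of
$\fsl$ with the same $2$-jet at $\infty$. The difference $W_1$ is $O(1/(1+|x|))$ in the
coordinate $x$. Since $\beta^*W_1(x)=e^{-r}W_1(e^rx)$, this proves \eqref{tail}.

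Now fix $\xi$ and let $\beta^{-1}o$ run over an isometric image of a $\G$-orbit. For
$0\le l\le j$, the region where $j\le r\le j+1$ and
$\operatorname{dist}(\xi,\xi_\beta)\ll e^{-l}$ is covered by $O(e^{j-l})$ unit balls. It
therefore contains $O(R^3e^{j-l})$ orbit points. Consequently the terms \eqref{tail} with
$j\le r\le j+1$ add up to $O(R^3(j+1)e^{-j})$.

It follows that
\[
V=\sum_{\beta\in g_i^{-1}\G}(\beta^*W-P_\beta)
\]
converges absolutely and uniformly, and that $V=O(R^3)$. For any $g\in G$, the field $g^*V$
differs from $\sum_{\beta\in g_i^{-1}\G g}(\beta^*W-P_\beta)$ by a convergent series of
elements of $\fsl$, hence by an element of $\fsl$. Taking $g=g_k$ and estimating the terms
with $r>R$ proves the asserted formula with $V$ in place of $V_\sv$.

Taking $g\in\G$ shows that $\gamma\mapsto V-\gamma_*V$ is a cocycle with values in $\fsl$.
It has size $O_\cU(R^3)$ on fixed generators. The tangent space of Teichm\"uller space is
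$H^1(\G,\fsl)$ (see \cite{We}), and the class of $\sv$ is represented by
$\gamma\mapsto V_\sv-\gamma_*V_\sv$. So there are $\sv=O_\cU(R^3)$ and $P\in\fsl$ such that
$V-V_\sv-P$ is $\G$-invariant. A continuous invariant field vanishes at the fixed points of
hyperbolic elements, and these are dense. Hence $V_\sv=V-P$.
\end{proof}

\subsection{Counting matched configurations}\label{count}
Let $p,q$ be positive integers. Consider arrays $(u_{ji})$ of points of $[0,1]$, where
$1\le j\le p$ and $1\le i\le4$. We say that the entry $(j',k)$ is a \emph{partner} of the
entry $(j,i)$ if there is $\beta\in\cB_{ik}$ such that
\[
(j',k,\beta)\ne(j,i,1),\qquad|\beta u_{j'k}-u_{ji}|\le1/q,\qquad|\beta'(u_{j'k})|\le R^5 .
\]
An array is \emph{matched} if every entry has a partner. Divide $[0,1]$ into $q$ equal
intervals, and accordingly divide $[0,1]^{4p}$ into $q^{4p}$ cells.

\begin{lem}
At most $(CpR^8)^{4p}q^{2p}$ cells contain a matched array, where $C$ is absolute.
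\end{lem}

\begin{proof}
In an interval of length $1/q$, the set where $|\beta'|\le R^5$ consists of at most two
intervals. Their images under $\beta$ have length at most $R^5/q$. So the interval containing
a partner leaves $O(R^8)$ possibilities for the interval containing the entry.

Next suppose that an entry is its own partner. Then $|\beta u-u|\le1/q$, where $\beta$ is
conjugate to a nontrivial element of $\G$. Sparseness, applied to a ball centred on the axis,
shows that the translation length is at least $R^{-2}$. Write
$\beta=\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)$ with determinant one. Then
$|a+e|\ge2+R^{-4}/4$. Put $\theta=R^{-2}/4$.

The set where $|\beta'-1|\ge\theta$ consists of $O(1)$ intervals, and $\beta u-u$ is monotone
on each of them. The solutions in this set fill $O(1)$ intervals of length $O(R^2/q)$.

Suppose there is also a solution with $|\beta'(u)-1|<\theta$. Conjugating by a translation,
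which does not change $c$, we may assume that $u=0$. We may also assume that $e>0$. Then
$|b/e|\le1/q$ and $|e-1|\le\theta$, so
\[
|a+e|=|e+e^{-1}+cb/e|\le2+2\theta^2+|c|/q .
\]
Therefore $|c|\ge qR^{-4}/8$. The whole set where $|\beta'-1|<\theta$ then consists of two
intervals of length $O(\theta/|c|)=O(R^2/q)$. Summing over $\beta$, we see that an entry
which is its own partner lies in one of $O(R^5)$ of the $q$ intervals.

In a matched array, draw an arrow from each entry to one of its partners. There are at most
$(4p)^{4p}$ such diagrams. Each component of a diagram contains exactly one cycle, and at
most $2p$ cycles have length greater than one. On each of these cycles choose the interval of
one entry freely, in $q$ ways. A cycle of length one allows $O(R^5)$ choices. Going backwards
along the arrows, we then have $O(R^8)$ choices for each remaining entry.
\end{proof}

\section{Proof of Proposition \ref{mainprop}}\label{proofmain}
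We may assume that $T_0$ is large and that the $C^J$-norms of $B$ and the $\psi_i$ are at
most one. Only finitely many derivatives will be used, and this determines $J$. Implied
constants may depend on $R,\cU,D,\kappa$, except in exponents, where they are absolute. Put
\[
p=2R,\qquad q=\lfloor e^{R/4}\rfloor,\qquad r=N^{-1/R}.
\]
Since $N\ge T_0^\kappa$, every fixed power of $\Lambda$ is $o(N^{1/R})$.

\subsection{Stationary phase}
Put $\by=\cL\bx=\bigl(x_1,x_2,\frac{x_3-x_1}\rho,\frac{x_4-x_2}\rho\bigr)$ and
\[
\Theta(\rho,\by,\zeta)=\rho^{-1}\bigl(\Psi(x_1,x_2,\zeta)-\Psi(x_3,x_4,\zeta)\bigr).
\]
This function is smooth up to $\rho=0$. On the support of the integrand, \eqref{Psi} gives
$|\partial_\zeta\Theta|+|\partial^2_\zeta\Theta|\gg1$. Take a fixed finite partition of unity
in $(\rho,\by,\zeta)$ such that on each piece one of two things happens. Either
$\partial_\zeta\Theta\ne0$, and the piece is negligible. Or there is a unique nondegenerate
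critical point $\zeta_*(\rho,\by)$, defined on a neighbourhood of the piece.

In the second case the method of stationary phase with parameters \cite[\S7.7]{Ho} writes the
$\zeta$-integral as
\[
(T\rho)^{-1/2}\mathcal A(T\rho,\by)\,e^{iT\rho\Phi(\by)},\qquad
\Phi(\by)=\Theta(\rho,\by,\zeta_*).
\]
The functions $\mathcal A$ and $\Phi$ have bounded derivatives, uniformly in $\rho$. As
$\zeta_*$ is critical, \eqref{Psi} shows that
\begin{equation}\label{ci}
c_i(\bx):=\partial_{x_i}\bigl[\rho\,\Phi(\cL\bx)\bigr]\quad\text{satisfies}\quad
|c_i(\bx)|\asymp1\qquad(i=1,\dots,4).
\end{equation}
Bound the integral over $\G_s\backslash G$ by the integral of the absolute value over
$\Omega$. It is then enough to prove, uniformly for $g\in\Omega$, that
$\int_{\cU_R}\sup_T|S|\,ds\ll T_0^{-2}N^{O(\log R/R)}$, where
\[
S=\int\mathcal A(T\rho,\cL\bx)\,e^{iT\rho\Phi(\cL\bx)}\prod_{i=1}^4f_{i,s}(g;x_i)\,d\bx .
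\]

The integral $S$ depends on $T$ only through $N'=T\rho\in[N,2N]$, and
\[
\sup|S|^p\ll\int_N^{2N}\bigl(|S|^p+|\partial_{N'}S|^p\bigr)dN' .
\]
The derivative $\partial_{N'}S$ has the same form as $S$. So we may fix $T$, at the cost of a
factor $N^{1/p}$. Cover $\cU_R$ by $O(r^{-d})$ balls of radius $r$ with centres
$s_0\in\cU_R$. By H\"older's inequality it remains to prove that
\begin{equation}\label{goal}
\Bigl(r^{-d}\int_{|s-s_0|\le r}|S|^p\,ds\Bigr)^{1/p}\ll T_0^{-2}N^{O(\log R/R)} .
\end{equation}

\subsection{Moving coordinates}
Let $|s-s_0|\le2r$. Replace each variable $x_i$ by $M(s,x_i)$, and write $M(s,\bx)$ for the
resulting quadruple. Then
\[
S=\int U(s,\bx)\,e^{iTF(s,\bx)}d\bx,\qquad F(s,\bx)=\rho\,\Phi(\cL M(s,\bx)).
\]
The amplitude $U$ is supported where $\bx$ is bounded and $|x_3-x_1|+|x_4-x_2|\ll\rho$. In
this region Lemma \ref{motion} gives
\begin{equation}\label{slow}
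\partial_s^j\cL M(s,\bx)\ll\Lambda^{|j|},\qquad\partial_s^jU(s,\bx)\ll\Lambda^{|j|}.
\end{equation}
Nothing else about $U$ will be used.

Cut the region into $O(\rho^2\ell_0^{-4})$ cubes of side $\ell_0=\rho\Lambda^{-4}$, and
discard those on which $U$ vanishes for all $s$. Fix a remaining cube, with a point $\bx^*$ in
it, and set $U=0$ outside the cube. For $|\bx-\bx^*|\ll\ell_0$ the point $\cL M(s,\bx)$
varies by $o(1)$. So $F$ is defined there, and $c_i(\bx)=(1+o(1))c_i(\bx^*)$.

A \emph{box of size $\ell$} is a product of four intervals of lengths
$\ell_i=\ell/|c_i(\bx^*)|$. By \eqref{ci}, the cube is covered by $O(1)$ disjoint boxes of
size $\ell_0$. We shall prove that each of them contributes
\begin{equation}\label{goal2}
\ll\ell_0^2\,T_0^{-2}N^{O(\log R/R)}
\end{equation}
to the left side of \eqref{goal}. This suffices, since $\rho^2\ell_0^{-2}=\Lambda^8$.

\subsection{The phase on a box}\label{phase}
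Let $Q$ be a box of size $\ell$ inside one of these boxes, where
$N^{2/R}/T_0\le\ell\le\ell_0$. Let $\bx^0$ be its lowest corner. Write
$x_i=x_i^0+\ell_iu_i$ with $u_i\in[0,1]$, and put $g_i=g\,n(x_i^0)a(\ell_i)$.

\begin{lem}
For $\bx\in Q$, the function $F_Q(s,\bx)=F(s,\bx)-F(s,\bx^0)$ satisfies
$\partial_s^jF_Q\ll\Lambda^{|j|}\ell$. For bounded $\sv$,
\[
\ell^{-1}\partial_\sv F_Q(s_0,\bx)=
\sum_{i=1}^4\Bigl(e_i\bigl[(g_i^*V_\sv)(u_i)-(g_i^*V_\sv)(0)\bigr]+b_iu_i\Bigr)+o(1),
\]
where $e_i=\pm1+o(1)$ and $b_i=O(\Lambda)$ do not depend on $\bx$. The expressions in square
brackets are $O(\Lambda)$.
\end{lem}

\begin{proof}
By Lemma \ref{motion}(i),
\[
\partial_s^j\bigl(\cL M(s,\bx)-\cL M(s,\bx^0)\bigr)\ll\Lambda^{|j|}\ell/\rho .
\]
Together with \eqref{slow} and the chain rule, this proves the first bound.

Write $\dot M=\partial_\sv M(s_0,\cdot)$. Then
$\partial_\sv F(s_0,\bx)=\rho\,\nabla\Phi(\cL\bx)\cdot\cL\dot M(\bx)$. By Taylor's formula,
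\[
\partial_\sv F_Q(s_0,\bx)=\sum_ic_i(\bx^0)\bigl(\dot M(x_i)-\dot M(x_i^0)\bigr)
+\rho\,\nabla^2\Phi(\cL\bx^0)\bigl[\cL(\bx-\bx^0),\cL\dot M(\bx^0)\bigr]
+O(\Lambda\ell^2/\rho).
\]
The second term is linear in $\bx-\bx^0$, with coefficients $O(\Lambda)$. The third is
$o(\ell)$. By Lemma \ref{motion}(ii) we may replace $\dot M(x_i)$ by
$(g^*V_\sv)(x_i)=\ell_i(g_i^*V_\sv)(u_i)$, with an error $O(\Lambda/T_0)=o(\ell)$. The last
assertion follows from this and Lemma \ref{motion}(i).
\end{proof}

\subsection{One step of the induction}\label{step}
We introduce auxiliary frequencies, whose purpose is to remove polynomial terms from the
phase. Put $v_i=(x_i-x_i^*)/\rho$ and $\Pi(\bx)=(v_1,\dots,v_4,v_1^2,\dots,v_4^2)$. For
$\xi\in\R^8$ let
\[
S_Q(s,\xi)=\int_QU(s,\bx)\,e^{iTF(s,\bx)+i\xi\cdot\Pi(\bx)}d\bx .
\]
Choose nonnegative Schwartz functions $\omega_1$ on $\R^d$ and $\omega_2$ on $\R^8$, both at
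least $1$ on the unit ball. We require that $\omega_1$ be supported in the ball of radius $2$
and that $\hat\omega_2$ have compact support. Let $\|\cdot\|_p$ be the $L^p$-norm for the
measure
\[
d\mu=r^{-d}\omega_1\Bigl(\frac{s-s_0}r\Bigr)\,N^{-24}\omega_2\Bigl(\frac\xi{N^3}\Bigr)\,ds\,d\xi ,
\]
which has bounded mass.

\begin{lem}
Let $Q$ be as in Section \ref{phase}. Divide it into $q^4$ boxes $Q'$ of size $\ell/q$. Then,
with an absolute constant $C$,
\[
\|S_Q\|_p\le(CR^9)^4\,q^2\max_{Q'}\|S_{Q'}\|_p+O(T_0^{-20}).
\]
\end{lem}

\begin{proof}
Expand $\|S_Q\|_p^p$ as a sum over $p$-tuples $(Q_1,\dots,Q_p)$ of the smaller boxes. A
choice of points $\bx_j\in Q_j$ gives an array $(u_{ji})$, and the $p$-tuples are the cells of
Section \ref{count}. By H\"older's inequality, each cell contributes at most
$\max\|S_{Q'}\|_p^p$. In view of Lemma \ref{count}, it suffices to show that a cell with no
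matched array contributes a negligible amount.

So fix an unmatched array. We must show that
\begin{equation}\label{osc}
\int\prod_{j=1}^pU_j(s)\,
\exp\Bigl(iT\sum_j\epsilon_jF_Q(s,\bx_j)+i\xi\cdot\sum_j\epsilon_j\Pi(\bx_j)\Bigr)\,d\mu
\end{equation}
is negligible. Here $\epsilon_j=(-1)^j$, and $U_j(s)$ is $U(s,\bx_j)$ or its conjugate. We
have replaced $F$ by $F_Q$, which is possible because $\sum\epsilon_j=0$.

The $\xi$-integral vanishes unless $\sum\epsilon_j\Pi(\bx_j)\ll N^{-3}$. Since
$\rho/\ell\le N$, we may therefore assume that
\begin{equation}\label{moments}
\sum_j\epsilon_ju_{jk}\ll N^{-1},\qquad\sum_j\epsilon_ju_{jk}^2\ll N^{-1}
\qquad(k=1,\dots,4).
\end{equation}

Let $(j_0,i)$ be an entry without a partner. Fix a smooth function $W_0$ supported in
$[-1,1]$ with $0\le W_0\le W_0(0)=1$. Apply Lemma \ref{bump} to the field
\[
W(u)=W_0\bigl(q(u-u_{j_0i})\bigr),\qquad\|W\|_{C^3}\ll q^3 .
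\]
We obtain a vector $\sv$ with $|\sv|\ll1$. The polynomials $P_k$ of that lemma satisfy
$P_k(u)-P_k(0)\ll\Lambda$ on $[0,1]$, by the last assertion of Lemma \ref{phase}. By
\eqref{moments}, these polynomials and the terms $b_ku_{jk}$ contribute $o(1)$ after
summation over $j$. Hence
\[
\ell^{-1}\sum_j\epsilon_j\,\partial_\sv F_Q(s_0,\bx_j)=
\sum_{j,k}\epsilon_je_k\sum_{\beta\in\cB_{ik}}\frac{W(\beta u_{jk})}{\beta'(u_{jk})}
+O(pq^3R^4e^{-R})+o(1),
\]
with an absolute constant in the $O$-term.

The term $(j,k,\beta)=(j_0,i,1)$ equals $\pm1+o(1)$. Since $(j_0,i)$ has no partner, each
other term either vanishes or has absolute value at most $2R^{-5}$. There are at most $4pR^3$
such terms, so their sum is at most $16/R$ in absolute value. Moreover
$pq^3R^4e^{-R}\le2R^5e^{-R/4}$. If $R_0$ is a large enough absolute constant and $T_0$ is
large, the right side therefore has absolute value at least $\frac12$.

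The second derivatives of $F_Q$ in $s$ are $O(\Lambda^2\ell)$, and $r\Lambda^2=o(1)$. So the
$\sv$-derivative of the phase in \eqref{osc} is at least $T\ell/4$ in absolute value on the
whole ball $|s-s_0|\le2r$. By \eqref{slow} and Lemma \ref{phase}, each integration by parts
in the direction $\sv$ gains a factor $O(1/(T\ell r))$. This is $O(N^{-1/R})$, hence
$O(T_0^{-\kappa/R})$. So \eqref{osc} is negligible, uniformly in the array.
\end{proof}

\subsection{End of the proof}
Let $Q_0$ be a box of size $\ell_0$. Apply Lemma \ref{step} repeatedly, until the size
$\ell_*=\ell_0q^{-k}$ falls below $N^{2/R}/T_0$. Then $q^k\le N$, so $k\ll(\log N)/R$ with an
absolute constant. For a box $Q$ of size $\ell_*$ we use the trivial bound
$\|S_Q\|_p\ll\ell_*^4$. For large $R_0$ we have $(CR^9)^4\le q^2$, so the error terms add up
to $O(N^4T_0^{-20})$. Altogether
\[
\|S_{Q_0}\|_p\ll(CR^9)^{4k}q^{2k}\ell_*^4+T_0^{-16}
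\ll N^{O(\log R/R)}\,\ell_0^2\,T_0^{-2}.
\]

It remains to set $\xi=0$. Let $\omega_3$ be a Schwartz function on $\R^8$ whose Fourier
transform equals $1$ on the unit ball. Since $\Pi(\bx)=o(1)$ on $Q_0$, we have
$S_{Q_0}(s,0)=\int S_{Q_0}(s,\xi)\omega_3(\xi)\,d\xi$. The range $|\xi|>N^3$ is negligible.
By H\"older's inequality,
\[
\Bigl(r^{-d}\int_{|s-s_0|\le r}|S_{Q_0}(s,0)|^p\,ds\Bigr)^{1/p}
\ll N^{24/p}\|S_{Q_0}\|_p+T_0^{-16}.
\]
This proves \eqref{goal2}, and with it Proposition \ref{mainprop}. \qed

\end{document}
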